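\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\par\medskip}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\Rk}{\medskip\noindent{\bf Remark} }
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Dirac}{\mathcal D}
\newcommand{\tg}{\tilde g}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defn}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\begin{document}
\title{Stable Immortal Ricci Flows on the Four-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using parallel spinors we prove that the standard smooth four-sphere
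carries a nonempty open set of metrics whose Ricci flows exist for all
time with bounded curvature. Thus the finite extinction theorem has no
analogue on $S^4$, even for generic initial metrics. After rescaling,
these flows collapse to hyperbolic three-orbifolds, while their
curvature concentrates in two copies of the Atiyah-Hitchin manifold.
With parallel spin$^c$ spinors the same argument gives open sets of
immortal flows on every odd dimensional sphere of dimension at least
five.
\end{abstract}

\section{Introduction}

One of the first things to ask about a geometric flow is whether it
can run forever. A solution of the Ricci flow
\be
\partial_t g=-2\Ric(g)
\ee
on a closed manifold is called immortal if it exists for all $t\ge0$.
There is no such solution on $S^2$, by the Gauss-Bonnet formula. There
is none on $S^3$ either, by the finite extinction theorem of Perelman
\cite{P} and Colding-Minicozzi \cite{CM}. It is this theorem that
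allows one to prove the Poincar\'e conjecture without studying the
long time behavior of the flow.

Much has since been learned about singularities in dimension four, see
\cite{Ba21}, \cite{KO26}. Any application to homotopy four-spheres
meets the corresponding question: {\em does every Ricci flow on $S^4$
become singular in finite time?} For topological purposes a dense set
of initial metrics would be enough. To our knowledge both forms of the
question have been open. We show that the answer to both is no.

Our tool comes from the stability theory of Einstein metrics. Let
\be
Ph=\nabla^*\nabla h-2\mathring Rh,\qquad
\mathcal Lh=Ph+\Ric\circ h+h\circ\Ric
\ee
be the Einstein operator and the Lichnerowicz Laplacian on symmetric
two tensors. Dai, Wang and Wei \cite{DWW1}, \cite{DWW2} use a parallel
spinor, and more generally a parallel spin$^c$ spinor, to turn $h$
into a twisted spinor and to compare $P$ with the square of a Dirac
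operator (see also \cite{W}). The four-sphere has no such spinor. But
a Ricci flow on it may have limits that do, and it turns out that the
stability of these limits is enough to trap the flow.

\begin{theo}\label{main}
There are a nonempty set $\mathcal U$ of smooth metrics on the
standard $S^4$, open in the $C^3$ topology, and a closed
three-orbifold $B$ of constant curvature $-1/4$, with the following
property. The Ricci flow $g(t)$ starting from any metric in
$\mathcal U$ is immortal and has uniformly bounded curvature. As
$t\to\infty$,
\begin{enumerate}
\item $(S^4,t^{-1}g(t))$ converges to $B$ in the Gromov-Hausdorff
sense;
\item for suitable base points, $(S^4,g(t))$ converges to the
Atiyah-Hitchin manifold, with a constant multiple of its metric.
\end{enumerate}
Infinitely many pairwise non-isometric orbifolds $B$ occur in this way.
\end{theo}

In particular the limit is not determined by the manifold. Since these
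flows never become singular, we also have

\begin{coro}
Consider any notion of Ricci flow through singularities which agrees
with the smooth flow as long as the latter exists. The metrics on
$S^4$ whose flows become extinct in finite time are not dense.
\end{coro}

The spin$^c$ version of the Bochner formula gives a companion result
in higher dimensions.

\begin{theo}\label{odd}
For every $m\ge2$, the standard $S^{2m+1}$ carries a nonempty
$C^3$-open set of metrics whose Ricci flows are immortal. Along these
flows $t^{-1}g(t)$ converges to a K\"ahler-Einstein orbifold.
\end{theo}

Here the openness is the new point. Individual immortal solutions on
odd dimensional spheres can be read off from the negative Sasakian
$\eta$-Einstein structures studied by Boyer, Galicki and Matzeu
\cite{BGM}.

Both theorems come from one stability result. We call a closed
Einstein orbifold of negative scalar curvature {\em strictly stable}
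if $P$ is positive definite on all symmetric two tensors. A {\em
capped circle bundle} is an orbifold circle bundle in which finitely
many singular points of the base may be filled in by Atiyah-Hitchin
manifolds; see Definition \ref{capped}.

\begin{theo}\label{general}
Let $(B,\gamma)$ be a closed, strictly stable orbifold with
$\Ric(\gamma)=-\frac12\gamma$, and let $M$ be a capped circle bundle
over $B$. Then $M$ carries a nonempty $C^3$-open set of metrics whose
Ricci flows are immortal with uniformly bounded curvature, and such
that $(M,t^{-1}g(t))$ converges to $(B,\gamma)$. At each cap the
unrescaled flow converges to a multiple of the Atiyah-Hitchin metric.
\end{theo}

No symmetry is assumed of the initial metric. Collapsing flows with
local abelian symmetry were analyzed by Lott \cite{Lo10}, and their
stability within the symmetric class by Knopf \cite{Kn}. For the flow
near a noncompact Ricci flat space see \cite{DK}, \cite{SW} in the ALE
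case and \cite{KO25} in the ALF case. Ancient or immortal flows
containing ALE bubbles were constructed by Brendle-Kapouleas
\cite{BK}, Deruelle-Ozuch \cite{DO} and Lott \cite{Lo25}. Like
\cite{BK}, we derive weighted estimates from Liouville theorems.

The geometry closest to ours is Foscolo's collapse of Ricci flat
metrics on the K3 surface to $T^3/\pm1$ \cite{F}. From it we take the
idea of placing dihedral ALF spaces at the singular points of a three
dimensional base. Our base is hyperbolic and expands. The two caps
have opposite orientations, and this allows the total space to be a
sphere.

In the next section we use the Bochner formula to prove a Liouville
theorem on the Atiyah-Hitchin manifold. Theorem \ref{general} is
proved in Section 3. In the last section we exhibit the spheres as
capped circle bundles, and end with a question.

\section{Parallel spinors and a Liouville type theorem}

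We first recall the formulas we need from \cite[Sections 2, 3]{DWW2}.
Let $\psi$ be a parallel spin$^c$ spinor of unit length, and put
\[
\Phi(h)=h_{ij}\,e_i\cdot\psi\otimes e^j .
\]
The map $\Phi$ is parallel and
${\rm Re}\langle\Phi(h),\Phi(h')\rangle=\langle h,h'\rangle$. Let
$\Dirac$ be the Dirac operator twisted by the cotangent bundle. If
$\psi$ is an ordinary parallel spinor, then
\be\label{boch0}
\Dirac^*\Dirac\,\Phi(h)=\Phi(Ph).
\ee
On a closed K\"ahler manifold with $\Ric=cg$, and with $\psi$ the
canonical spin$^c$ spinor,
\be\label{boch1}
\int\langle Ph,h\rangle=\int|\Dirac\Phi(h)|^2-2c\int|h_H|^2,
\ee
where $h_H$ is the Hermitian part of $h$. If $h_H=0$ and
$\Dirac\Phi(h)=0$, then $h$ is identified with a harmonic $(0,1)$-form
with values in the holomorphic tangent bundle $\Theta$. The proofs
consist of local computations and integration by parts, so they apply
to orbifolds.

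\begin{prop}\label{strict}
The following closed orbifolds are strictly stable:
\begin{enumerate}
\item K\"ahler-Einstein orbifolds with negative scalar curvature and
$H^1(\Theta)=0$;
\item three-orbifolds of constant curvature $-\kappa<0$.
\end{enumerate}
\end{prop}

\Pf The first case follows from (\ref{boch1}) and Hodge theory. The
second is Koiso's argument \cite[Chapter 12]{Bes}. On multiples of the
metric $P=\nabla^*\nabla+4\kappa$. On trace-free tensors
$P=\nabla^*\nabla-2\kappa$, while
$\int|\nabla h|^2-3\kappa\int|h|^2=\int|d^\nabla h|^2+\int|\delta h|^2\ge0$.
\qed

Now let $(X,g_X)$ be the Atiyah-Hitchin manifold, the moduli space of
centered monopoles of charge two. It is a complete hyperk\"ahler
four-manifold with fundamental group $\mathbb Z_2$, so it has a
parallel spinor. We use the following known facts.

\medskip\noindent
(AH1) \cite{AH} The group $SO(3)$ acts isometrically on $X$, with one
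singular orbit $\RP^2$, the {\em core}. Every other orbit is the space
$Y=SO(3)/(\mathbb Z_2\times\mathbb Z_2)$ of triples
$(\ell_1,\ell_2,\ell_3)$ of mutually orthogonal lines in $\R^3$. The
manifold $X$ is a plane bundle over the core, whose circle bundle is
the map $Y\to\RP^2$ given by $\ell_1$.

\medskip\noindent
(AH2) \cite{AH}, \cite{GM} Let $\pi:Y\to\RP^2$ be the map given by
$\ell_2$. It is a circle bundle with structure group $O(2)$. Let
$\theta$ be its invariant connection form, which is defined up to sign
and has period $2\pi$. There is a proper invariant function $r\ge1$,
increasing with the distance from the core, such that on $\{r\ge10\}$
\be\label{alf}
|\nabla^j(g_X-G)|\le C_jr^{-1-j},\qquad
G=dr^2+r^2g_{\RP^2}+\theta^2 .
\ee
Here $g_{\RP^2}$ has curvature one. In particular $|\Rm|=O(r^{-3})$
and the volume growth is cubic.

\medskip\noindent
(AH3) There is no nonzero $L^2$ harmonic two-form on $X$. Indeed, on
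the double cover the space of such forms is one dimensional \cite{Hi},
\cite{HHM}. It is spanned by Sen's form, which is odd under the deck
transformation \cite{Se}.

\medskip
Where $r$ is large, the circle is much shorter than $r$. If we unwrap
it over a ball of radius $r/10$ in the base, we obtain a region with
bounded geometry at scale $r$. Local estimates will always be applied
on such covers. When the metric is multiplied by $r_i^{-2}$ with
$r_i\to\infty$, these covers converge to open subsets of the flat space
$\R^3\times\R$, and the deck translations become dense in $\R$. A
locally uniform limit of tensors is therefore $\R$-invariant. Its
horizontal and vertical components patch together on the double cover
of the limit cone, and give an $\R$-invariant tensor on
\[
X_\infty=(\R^3\setminus\{0\})\times\R .
\]
On $X_\infty$ we write $r=|x|$ for $x\in\R^3$.

\begin{lem}\label{kernel}
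If $Ph=0$ on $X$ and $|h|=O(r^{-1})$, then $h=0$.
\end{lem}

\Pf The trace of $h$ is a harmonic function tending to zero, so it
vanishes. Hence $h=\sum_{j=1}^3\omega_j\circ\beta_j$, where the
$\omega_j$ are the parallel self-dual forms and the $\beta_j$ are
anti-self-dual. The Lichnerowicz Laplacian commutes with parallel
bundle maps, so each $\beta=\beta_j$ is annihilated by the Hodge
Laplacian. By local estimates $|\nabla\beta|=O(r^{-2})$. When we
integrate by parts over $\{r\le R\}$ the boundary term is $O(R^{-1})$,
and therefore $d\beta=0$.

We claim that $|\beta|=O(r^{-7/4})$. If not, let $\epsilon_i\to0$ and
put $w_i=r^{-7/4}+\epsilon_ir^{-1/2}$. The function $|\beta|/w_i$
tends to zero at infinity, so it attains its maximum at a point $x_i$.
These maxima tend to infinity, hence so does $r(x_i)$. Multiply the
metric by $r(x_i)^{-2}$ and normalize $\beta$ to have norm one at
$x_i$. A subsequence converges to a nonzero, $\R$-invariant, closed
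anti-self-dual form on $X_\infty$, bounded by $r^{-7/4}+r^{-1/2}$. Its
components are harmonic functions on $\R^3\setminus\{0\}$. By the
bound, the form is $\beta_0/r$ with $\beta_0$ constant. Then
$dr\wedge\beta_0=0$. This is impossible, since a nonzero
anti-self-dual form is nondegenerate.

Thus $\beta\in L^2$, and $\beta=0$ by (AH3). \qed

We can now prove the main result of this section.

\begin{theo}\label{liouville}
Let $0<\sigma<1$, and let $I$ be $(-\infty,0]$ or $[-S,0]$. Let
$h(t)$, $t\in I$, be a solution of $\partial_th=-Ph$ on $X$, or an
$\R$-invariant solution on $X_\infty$, with $|h|\le Cr^{-\sigma}$. If
$I=[-S,0]$, assume also that $h(-S)=0$. Then $h=0$.
\end{theo}

\Pf On $X_\infty$ each component $u$ of $h$ solves the heat equation
on $\R^3\setminus\{0\}$. If $\eta_\epsilon$ is a standard cutoff
function vanishing near the origin and equal to one for
$r\ge\epsilon$, then
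\be\label{remove}
\int|u|\,(|\nabla\eta_\epsilon|+|\nabla^2\eta_\epsilon|)
=O(\epsilon^{1-\sigma}).
\ee
So $u$ is a distributional solution on $\R^3$, and $u(t)$ is obtained
from $u(s)$, $s<t$, by convolution with the heat kernel. This settles
the case of a finite interval. It also gives
$|u(t)|\le C(t-s)^{-\sigma/2}$, and in the other case we let
$s\to-\infty$.

On $X$, Kato's inequality gives
\be\label{kato}
(\partial_t+\nabla^*\nabla)|h|\le Cr^{-3}|h|
\ee
in the weak sense. For a finite interval the maximum principle for
bounded subsolutions shows that $h=0$. Assume from now on that
$I=(-\infty,0]$.

We first improve the decay. Let $\zeta$ be the distance from the core
and $A(\tau)$ the volume of the orbit $\{\zeta=\tau\}$. The function
\[
v=\int_\zeta^\infty\frac1{A(\tau)}
\Big(\int_{\{\zeta\le\tau\}}r^{-3-\sigma}\,dV\Big)d\tau
\]
satisfies $\nabla^*\nabla v=r^{-3-\sigma}$ and $0<v\le Cr^{-1}$. By
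(\ref{kato}), $|h|-C'v$ is a bounded subsolution of the heat equation
for some $C'$. Hence for $s<t$,
\[
|h(t)|-C'v\le Ce^{-(t-s)\nabla^*\nabla}r^{-\sigma}.
\]
The right side tends to zero pointwise as $s\to-\infty$. Indeed, for
any $\epsilon>0$ the function $r^{-\sigma}$ is at most $\epsilon$ plus
a function of compact support, and $X$ has no nonzero $L^2$ harmonic
function. We conclude that $|h|\le Cr^{-1}$. Local estimates now give
\[
|\nabla^jh|\le C_jr^{-1-j},\qquad
|\nabla^j\dot h|\le C_jr^{-3-j},
\]
uniformly in $t$, where $\dot h=\partial_th$.

The tensor $h$ need not be in $L^2$, but the energy
$e(t)=\int_X|\Dirac\Phi(h)|^2$ is bounded on $I$, and $\dot h\in L^2$.
The decay allows us to integrate by parts, and (\ref{boch0}) yields
\[
e'(t)=-2\int_X|\dot h|^2,\qquad
\frac d{dt}\int_X|\dot h|^2=-2\int_X|\Dirac\Phi(\dot h)|^2\le0 .
\]
So $\int_X|\dot h|^2$ is nonnegative, nonincreasing and integrable on
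$(-\infty,0]$. It must vanish. Thus $Ph=0$, and Lemma \ref{kernel}
finishes the proof. \qed

\Rk The choice of $X$ matters. The Taub-NUT space also has a parallel
spinor, but it carries an $L^2$ harmonic two-form, and Lemma
\ref{kernel} fails for it.

\section{Stability of collapsing solutions}

Throughout this section $(B,\gamma)$ is a closed, connected, strictly
stable orbifold with $\Ric(\gamma)=-\frac12\gamma$. Thus $t\gamma$ is
a Ricci flow.

\begin{defn}\label{capped}
A capped circle bundle over $B$ is a closed manifold $M$, with a
continuous map $p:M\to B$ and a finite set $\Sigma\subset B$, such
that the following hold.
\begin{enumerate}
\item Over $B\setminus\Sigma$, the map $p$ is a smooth orbifold circle
bundle with structure group $O(2)$.
\item The set $\Sigma$ is empty unless $\dim B=3$. Each point of
$\Sigma$ is the center of a ball $\{\rho<\rho_0\}$ on which
$\gamma=d\rho^2+4\sinh^2(\rho/2)\,g_{\RP^2}$.
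\item The preimage of such a ball, called a cap, is identified with
$X$. The core lies over the center. Away from the core, $\rho$ is an
increasing reparametrization of $r$, and on each orbit the circle
bundle is $\pi:Y\to\RP^2$.
\end{enumerate}
\end{defn}

We may assume that $\rho_0\le1/2$. If $\Sigma$ is empty we set
$\rho_0=1/2$. Choose a connection $\theta$ over $B\setminus\Sigma$
which agrees with that of (AH2) on the caps, shrinking $\rho_0$ if
necessary.

We begin with an approximate solution $\tg_t$, defined for $t\ge t_0$
with $t_0$ large. Outside the caps set $\tg_t=t\gamma+\theta^2$. For
each cap choose a radial diffeomorphism $\phi_{t_0}$ onto
$\{r<\rho_0\sqrt{t_0}\}\subset X$ such that $r=\rho\sqrt{t_0}$ where
$\rho\ge\rho_0/2$. Let $\xi$ be a radial vector field on $X$ which
vanishes near the core and equals $r\partial_r$ for $r\ge10$. Define
$\phi_t$ by
\[
\partial_t\phi_t=\frac1{2t}\,\xi\circ\phi_t .
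\]
Then $\phi_t$ maps the cap onto $\{r<\rho_0\sqrt t\}$. Let $\chi$ be a
cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On
the cap we set
\begin{align*}
\tg_t&=\phi_t^*\Big(\chi(rt^{-1/3})\,g_X+(1-\chi(rt^{-1/3}))\,G_t\Big),\\
G_t&=dr^2+4t\sinh^2\Big(\frac r{2\sqrt t}\Big)g_{\RP^2}+\theta^2 .
\end{align*}
The local scale is the function $r_t$ equal to $r\circ\phi_t$ on the
caps and to $\rho_0\sqrt t$ elsewhere. Note that
$|\partial_t\log r_t|\le C/t$.

Once a point of a cap has $r_t\ge10$, the ratio $r_t/\sqrt t$ stays
constant. From now on we use this ratio as its coordinate $\rho$. In
this way $\{r_t\ge10\}$ is identified, consistently in time, with a
part of the circle bundle over $B$. On
\[
M_t^{\rm out}=\{r_t\ge2t^{1/3}\}
\]
we then have $\tg_t=t\gamma+\theta^2$ and $\partial_t\tg_t=\gamma$. In
particular $\tg_t$ is smooth on $M$, and $(M,t^{-1}\tg_t)$ converges
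to $(B,\gamma)$. Norms and covariant derivatives below refer to
$\tg_t$.

\begin{lem}\label{error}
Let $\mathcal E=-2\Ric(\tg_t)-\partial_t\tg_t$. Then
\[
|\Rm(\tg_t)|\le Cr_t^{-2},\qquad
|\partial_t\tg_t|\le Ct^{-1},\qquad
|\mathcal E|\le Ct^{-1/3}r_t^{-2}.
\]
The same bounds hold for $r_t^{j+2l}\nabla^j\partial_t^l$ of these
tensors, with constants depending on $j$ and $l$.
\end{lem}

\Pf On $M_t^{\rm out}$ the curvature $F=d\theta$ satisfies
$|\nabla^jF|\le C_jr_t^{-2-j}$. By O'Neill's formulas the curvature of
$t\gamma+\theta^2$ differs from that of the local product metric by
$O(|\nabla F|+|F|^2)$. Since $t\gamma$ is a Ricci flow, we get
$|\mathcal E|\le Cr_t^{-3}\le Ct^{-1/3}r_t^{-2}$.

For $t^{1/3}\le r\le2t^{1/3}$ we have $g_X-G=O(r^{-1})$ and
$G_t-G=O(r^2/t)$. Both are $O(t^{-1/3})$, together with their scale
invariant derivatives. As $g_X$ is Ricci flat, it follows that
$|\Ric(\tg_t)|\le Ct^{-1/3}r_t^{-2}$ outside $M_t^{\rm out}$. There
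the Lie derivative along $\xi/2t$ and the explicit time derivative are
both $O(t^{-1})$, and $t^{-1}\le4t^{-1/3}r_t^{-2}$. The bounds on
derivatives follow by differentiating these expressions. \qed

We compare a Ricci flow with $\tg_t$ in the DeTurck gauge,
\[
\partial_tg=-2\Ric(g)+L_Wg,\qquad
W^k=g^{ij}\big(\Gamma(g)^k_{ij}-\Gamma(\tg_t)^k_{ij}\big).
\]
Solutions of this equation are Ricci flows up to a family of
diffeomorphisms. For $h=g-\tg_t$ it reads
\be\label{deturck}
\partial_th=-\mathcal Lh+\mathcal E+Q(h),\qquad
Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h,
\ee
where the contractions have coefficients depending smoothly on $h$ for
$|h|<1/2$.

Let us examine the linear equation $\partial_tk=-\mathcal Lk$ for an
$\R$-invariant tensor on the local product $t\gamma+dz^2$. Write
\[
k=t\,k_0+\sqrt t\,(\alpha\otimes dz+dz\otimes\alpha)+u\,dz^2,\qquad
f=(k_0,\alpha,u),\qquad s=\log t .
\]
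Here $\alpha$ is a one-form on $B$ with values in the flat line bundle
of fiber orientations, and $|k|$ is uniformly comparable to
$|f|_\gamma$. Since $\mathcal L_\gamma=P_\gamma-1$, the equation
becomes
\be\label{base}
\partial_sf=-\mathcal Af,\qquad
\mathcal A=P_\gamma\oplus\big(dd^*+d^*d+\tfrac12\big)\oplus\nabla^*\nabla .
\ee
By strict stability $\mathcal A\ge0$, and its kernel is spanned by
$(0,0,1)$. This direction changes the length of the circle. Let $\mu$
be the smallest positive eigenvalue of $\mathcal A$. If $u$ has mean
zero, then
\be\label{gap}
\|e^{-s\mathcal A}f\|_{C^3(B)}\le Ce^{-\mu s}\|f\|_{L^2(B)}
\qquad(s\ge1).
\ee

Fix $0<\sigma<\min(\mu,1/3)$ and define
\[
w_t=\Big(\frac{\rho_0\sqrt t}{r_t}\Big)^\sigma,\qquad
\|h\|_{t,j}=\sup_M\,w_t^{-1}\sum_{l=0}^jr_t^l|\nabla^lh| .
\]
We have $1\le w_t\le t^{\sigma/2}$. On $M_t^{\rm out}$ the weight is
the fixed function $w=\max(1,(\rho_0/\rho)^\sigma)$, which lies in
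$L^2(B)$. If there are no caps, then $w=1$.

We shall use the standard local estimates for (\ref{deturck}); compare
\cite{Ba14}. By Lemma \ref{error}, parabolic neighborhoods of size
comparable to $r_t$ have bounded geometry after unwrapping and
rescaling, and $w_t$ varies on them by a bounded factor. By
interpolation the H\"older norm of $Q(h)$ is at most $C\sup|h|$ times
the parabolic $C^{2,1/2}$ norm of $h$. So if $\sup|h|$ is smaller than
a fixed $\epsilon_0$, this term can be absorbed in the Schauder
estimates. For a solution on $[T,t']$, the scale invariant parabolic
$C^{2,1/2}$ norm of $h$ near $(x,t)$ is then at most
\be\label{schauder}
Cw_t(x)\Big(\sup_{T\le\tau\le t'}\|h(\tau)\|_{\tau,0}
+\|h(T)\|_{T,3}+T^{-1/3}\Big).
\ee
Where $t-T\ge r_t^2$, the same bound holds for derivatives of any
order. Moreover the solution can be continued as long as
$\sup|h|<\epsilon_0$.

\begin{lem}\label{limits}
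Fix $\Lambda>1$. Let $T_i\to\infty$ and $T_i<t_i\le\Lambda T_i$, and
let $h_i$ solve (\ref{deturck}) on $[T_i,t_i]$. Assume that
\[
\sup_t\|h_i(t)\|_{t,0}+\|h_i(T_i)\|_{T_i,3}\le C\delta_i,\qquad
\delta_iT_i^{1/3}\to\infty,\qquad \delta_iT_i^{\sigma/2}\to0 .
\]
Then the following hold along a subsequence. In each rescaling, time
and the tensors $h_i$ are rescaled together with the metric.
\begin{enumerate}
\item[(a)] Let $x_i\in M$ and suppose that $r_i=r_{t_i}(x_i)$ is
$o(\sqrt{T_i})$. Shift $t_i$ to $0$ and rescale by $r_i^{-2}$. Then
$h_i/(\delta_iw_{t_i}(x_i))$ converges to a solution of
$\partial_tk=-Pk$ with $|k|\le Cr^{-\sigma}$, either on a rescaled
copy of $X$, or on $X_\infty$ and $\R$-invariant. Its time interval is
the limit of $[(T_i-t_i)/r_i^2,0]$.
\item[(b)] Rescale by $T_i^{-1}$. Then $h_i/\delta_i$ converges
locally over $B\setminus\Sigma$ to an $\R$-invariant tensor whose
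components satisfy $f(s)=e^{-s\mathcal A}f(0)$.
\end{enumerate}
The convergence is locally $C^2$ in space, uniformly up to the initial
time, and smooth at later times.
\end{lem}

\Pf Since $\sup|h_i|\le C\delta_i(\Lambda T_i)^{\sigma/2}\to0$, the
estimate (\ref{schauder}) applies and gives convergent subsequences.
For the same reason $Q(h_i)$ disappears in the limit. So does
$\mathcal E$, by Lemma \ref{error} and the assumption
$T_i^{-1/3}=o(\delta_i)$.

In case (a) the time derivatives of the rescaled background and of
$\log r_t$ are $O(r_i^2/T_i)$, so the limit background is static. If
$r_i$ is bounded, it is a rescaled copy of $X$. If $r_i\to\infty$, it
is $X_\infty$, because on a cap the background differs from $G$ by
$O(r^{-1}+r^2/t)$. The bound on $k$ comes from the form of the weight.

In case (b) the limit background is locally $t\gamma+dz^2$. Hence $f$
solves (\ref{base}) on $B\setminus\Sigma$, and $|f|\le Cw$. By the
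cutoff estimate (\ref{remove}), $f$ is a weak solution on all of $B$.
It is continuous in $s$ with values in $L^2$, by dominated
convergence. Pairing with the eigensections of $\mathcal A$ gives
$f(s)=e^{-s\mathcal A}f(0)$. \qed

The next proposition is the inductive step. A small rescaling of the
initial metric removes the kernel of $\mathcal A$.

\begin{prop}\label{step}
There are constants $\Lambda\ge3$, $K$ and $T_*$ with the following
property. Let $T\ge T_*$ and let $g$ be a smooth metric with
$\|g-\tg_T\|_{T,3}\le T^{-\sigma}$. Then there is a number $c$, with
$|c|\le KT^{-\sigma}$, such that the solution of (\ref{deturck}) with
$h(T)=(1+c)g-\tg_T$ exists on $[T,\Lambda T]$ and satisfies
\[
\sup_t\|h(t)\|_{t,0}\le KT^{-\sigma},\qquad
\|h(\Lambda T)\|_{\Lambda T,3}\le(\Lambda T)^{-\sigma}.
\]
\end{prop}

\Pf Let $\pm\nu$ be the unit vertical vector field, and let $-c$ be
the average of $(g-\tg_T)(\nu,\nu)$ over $M_T^{\rm out}$. Since $w$ is
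integrable, $c=O(T^{-\sigma})$. Thus
\[
\|h(T)\|_{T,3}\le C_1T^{-\sigma},
\]
and the average of $h(T)(\nu,\nu)$ over $M_T^{\rm out}$ is $-c^2$.

Suppose that $|f(0)|\le C_1w$ and that its last component has mean
zero. Let $k(t)$ be the tensor with components $e^{-s\mathcal A}f(0)$.
By (\ref{gap}) there is a constant $C_2$ such that for every
$\Lambda\ge3$,
\be\label{decay}
\sum_{l=0}^3\Lambda^{l/2}|\nabla^lk(\Lambda)|\le C_2\Lambda^{-\mu}
\ee
with respect to $\Lambda\gamma+dz^2$. We fix $\Lambda$ so large that
$C_2\Lambda^{-\mu}<\Lambda^{-\sigma}$.

We claim that for some $K$ and all large $T$, the first estimate holds
on the part of $[T,\Lambda T]$ where the solution exists. Otherwise
there are $K_i\to\infty$, $T_i\to\infty$, solutions $h_i$, and first
times $t_i\le\Lambda T_i$ at which
\[
\|h_i(t_i)\|_{t_i,0}=\delta_i:=K_iT_i^{-\sigma}.
\]
We may choose $T_i$ so large that $K_iT_i^{-\sigma/2}\to0$. Then Lemma
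\ref{limits} applies, and the initial values of $h_i/\delta_i$ tend to
zero in the weighted norm. Let $x_i$ be a point where the norm at time
$t_i$ is attained. If $r_i=o(\sqrt{T_i})$ along a subsequence, the
limit in (a) has norm one at the base point at time zero. It is either
ancient or zero at its initial time, contradicting Theorem
\ref{liouville}. In the remaining case $x_i$ stays over a compact
subset of $B\setminus\Sigma$, so the limit in (b) is nonzero. But
$f(0)=0$, again a contradiction. This proves the claim. For large $T$
it gives $\sup|h|<\epsilon_0$, so the solution exists on
$[T,\Lambda T]$.

Suppose now that the second estimate fails for a sequence
$T_i\to\infty$, at points $x_i$. Apply Lemma \ref{limits} with
$\delta_i=T_i^{-\sigma}$ and $t_i=\Lambda T_i$. If
$r_i=o(\sqrt{T_i})$ along a subsequence, the limit in (a) is ancient
and has nonzero $3$-jet at the base point. This contradicts Theorem
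\ref{liouville}. Otherwise consider the limit in (b). It has
$|f(0)|\le C_1w$. The last component of $f(0)$ has mean zero, by
dominated convergence and because $T_i^\sigma c_i^2\to0$. Since
$w\ge1$ and $r_t\le\sqrt t$, the estimate (\ref{decay}) at the limit
of the points $x_i$ gives $\Lambda^{-\sigma}\le C_2\Lambda^{-\mu}$.
This contradicts the choice of $\Lambda$. \qed

\noindent{\bf Proof of Theorem \ref{general}:} Fix $T\ge T_*$ with
$KT^{-\sigma}<1/2$, and let
\[
\mathcal U=\{\,g:\ \|g-\tg_T\|_{T,3}<T^{-\sigma}\}.
\]
This set is nonempty and open in the $C^3$ topology. Let
$g_0\in\mathcal U$ and $T_j=\Lambda^jT$. We apply Proposition
\ref{step} repeatedly. From $g_j$ it produces a number $c_j$, a
solution $h_j$ on $[T_j,T_{j+1}]$, and the metric
$g_{j+1}=\tg_{T_{j+1}}+h_j(T_{j+1})$, which again satisfies the
hypothesis. Since $|c_j|\le KT_j^{-\sigma}$, the products
$\lambda_j=\prod_{i\le j}(1+c_i)$ converge to a number $\lambda>0$.

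Put $\tau_0=0$ and $\tau_{j+1}=\tau_j+(T_{j+1}-T_j)/\lambda_j$. The
Ricci flow is invariant under diffeomorphisms and parabolic rescaling.
By induction, the flow $g(t)$ starting from $g_0$ exists on
$[\tau_j,\tau_{j+1}]$, where it is isometric to
\[
\lambda_j^{-1}\big(\tg_{t'}+h_j(t')\big),\qquad
t'=T_j+\lambda_j(t-\tau_j).
\]
As $\tau_j\to\infty$, the flow is immortal. By (\ref{schauder}) the
scale invariant $C^2$ norm of $h_j$ is $O(T_j^{-\sigma/2})$. With
Lemma \ref{error} this bounds the curvature uniformly. Since
$t'/t\to\lambda$, the metrics $t^{-1}g(t)$ have the same limit as
$\tg_{t'}/t'$, namely $(B,\gamma)$. Finally, on a cap $\tg_{t'}$ is
isometric to $g_X$ for $r\le t'^{1/3}$. So the pointed limit of $g(t)$
there is $\lambda^{-1}g_X$. \qed

\section{Spheres as capped circle bundles}

It remains to find strictly stable bases for the spheres. We start
with a description of $S^4$ as a capped circle bundle in the
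topological sense, over a spherical orbifold. We then change the base
to a hyperbolic one without changing the total space.

Regard $S^4$ as the unit sphere in the space of trace-free symmetric
$3\times3$ matrices $A$, with eigenvalues
$\lambda_1\ge\lambda_2\ge\lambda_3$. The conjugation action of $SO(3)$
has two singular orbits,
\[
R_+=\{\lambda_2=\lambda_3\},\qquad R_-=\{\lambda_1=\lambda_2\},
\]
which are projective planes at distance $\pi/3$. The three eigenlines
identify every other orbit with $Y$. As observed in \cite{AH},
$S^4\setminus R_-$ is equivariantly diffeomorphic to $X$. The antipodal
map $A\mapsto-A$ gives the same for $S^4\setminus R_+$. In both cases
$\ell_2$ is the middle eigenline.

Let $\iota(x_0,x)=(x_0,-x)$ on $S^3\subset\R\times\R^3$, and let
$B_0=S^3/\iota$. Its singular points are the two poles. Define
\[
p:S^4\to B_0,\qquad p(A)=[\cos s,\ v\sin s],
\]
where $s=3\,{\rm dist}(A,R_+)$ and $v$ is a unit eigenvector for
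$\lambda_2$. Away from the poles $p$ is a circle bundle with structure
group $O(2)$. Near the poles it has the form required of a cap.

Write $x=(x_1,x_2,x_3)$, and split $B_0=V\cup V'$ into the images of
the solid tori $\{x_1^2+x_2^2\le1/2\}$ and $\{x_1^2+x_2^2\ge1/2\}$.
Then $V$ contains the poles, and $V'$ is a solid Klein bottle. The
image of the annulus $\{x_1=0,\ x_2^2\le1/2\}$ is a disc $D\subset V$
through both poles. The curve $\partial D$ lifts to two longitudes of
the first solid torus.

If $Z\subset S^4$ is the preimage of a region in $B_0$, we call a
smooth properly embedded disc in $Z$ {\em untwisted} if the following
holds. Its boundary is a section of $p$ over a simple closed curve,
and the normal line field on the boundary given by the fiber direction
extends to a normal line field on the whole disc.

\begin{lem}\label{disc}
There is an untwisted disc in $p^{-1}(V)$ lying over $D$.
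\end{lem}

\Pf Over $D$ minus the poles the middle eigenline is orthogonal to the
first basis vector $e_1$. So $p$ has a section for which $e_1$ is an
eigenvector for $\lambda_1$, and a section for which it is an
eigenvector for $\lambda_3$. Cut $D$ along an arc separating the poles.
Use the first section on the side of $p(R_+)$ and the second on the
side of $p(R_-)$. Interpolate between them on a strip around the arc,
where the bundle is trivial.

Let $\hat D$ be the closure of this section. It meets $R_\pm$ at
$A_\pm=\pm{\rm diag}(2,-1,-1)/\sqrt6$. Near these points it coincides
with the great two-sphere of matrices having $e_1$ as an eigenvector.
Hence $\hat D$ is a smooth embedded disc.

The fiber direction defines a normal line field on
$\hat D\setminus\{A_\pm\}$. Its indices at $A_\pm$ lie in
$\frac12\mathbb Z$. Their signs depend on the orientation of $S^4$,
but not on that of $\hat D$. The antipodal map exchanges the germs of
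$\hat D$ at $A_\pm$, sends fibers to fibers, and reverses the
orientation of $S^4$. So the two indices cancel, and the line field on
$\partial\hat D$ extends over $\hat D$. \qed

The next lemma is the reason for considering untwisted discs. It is a
form of the familiar fact that the square of a Gluck twist is trivial;
compare the torus surgeries of Montesinos \cite{Mo}.

\begin{lem}\label{twist}
Let $Z$ be a compact four-manifold, $\Omega$ an annulus, and
$S^1\times\Omega\subset\partial Z$. Suppose that for an interior point
$a_0\in\Omega$, the circle $S^1\times\{a_0\}$ bounds a properly
embedded disc in $Z$ over which the product framing extends. Let
$\vartheta:\Omega\to\R$ be $0$ near one boundary circle and $4\pi q$
near the other, with $q\in\mathbb Z$. Then the diffeomorphism of
$\partial Z$ given by
\[
\tau(z,a)=(e^{i\vartheta(a)}z,a)
\]
on $S^1\times\Omega$, and by the identity elsewhere, extends over $Z$.
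\end{lem}

\Pf Changing $\vartheta$ in the interior changes $\tau$ by an isotopy.
So we may assume that $\vartheta$ is constant near a small disc
$\Omega_0$ around $a_0$. By the assumption on the framing, a collar of
$S^1\times\Omega$ together with a neighborhood of the given disc is
\[
U=(S^1\times\Omega\times[0,1])\cup(D^2\times\Omega_0),
\]
glued along $S^1\times\Omega_0\times\{1\}$ by the identity. The circle
acts on $U$, and rotation by $\vartheta(a)$ extends $\tau$ over $U$.
To extend further it suffices to show that this rotation is isotopic
to the identity, relative to the boundary, on the inner face
\[
U'=\big(S^1\times(\Omega\setminus{\rm int}\,\Omega_0)\big)
\cup(D^2\times\partial\Omega_0).
\]

The orbit space of $U'$ is the pair of pants
$\Omega\setminus{\rm int}\,\Omega_0$. Choose an arc in it, with both
ends on $\partial\Omega_0$, which separates the two components of
$\partial\Omega$. Its preimage is a two-sphere on which the circle
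acts by rotation. Deform $\vartheta$ linearly, relative to the
boundary, to an invariant function which equals $0$ or $4\pi q$
outside a neighborhood $S^2\times[0,1]$ of this sphere, and depends
only on the second coordinate inside. The resulting diffeomorphism is
given by a loop in $SO(3)$ making $2q$ full turns. This loop is
contractible. \qed

We now choose the curve along which to twist. Since $\hat D$ is
untwisted, it has a disjoint parallel copy $\hat D'$ whose boundary
lies over a parallel copy of $\partial D$ in $\partial V$. Join these
two curves in $\partial V$ by a properly embedded arc $b\subset V'$.

We use a theorem of Myers \cite[Theorem 1.1]{My}. In a compact
connected three-manifold, orientable or not, with no spheres or
projective planes in its boundary, every proper arc is homotopic
relative to its ends to one with excellent exterior. When the boundary
of the exterior is connected and has negative Euler characteristic,
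this means by Thurston's theorem \cite{Th} that the exterior is
hyperbolic with totally geodesic boundary. We choose $b$ in this way,
and let $E\subset V'$ be its exterior.

Let $H$ be the union of $V$ and the one-handle around $b$, so that
$B_0=H\cup E$. Let $J\subset\partial H$ be the band sum of the two
parallel curves along a band through this handle. Lift the band by a
section of $p$ which agrees with $\partial\hat D$ and
$\partial\hat D'$ at its ends. The fiber direction is normal to the
lifted band. Therefore its union with $\hat D$ and $\hat D'$ is an
untwisted disc in $p^{-1}(H)$, with boundary over $J$.

\begin{lem}\label{hyp}
The preimage of $J$ in $S^3$ is a hyperbolic link $J_1\cup J_2$.
\end{lem}

\Pf Let $\tilde H$ and $\tilde E$ be the preimages of $H$ and $E$, and
let $F$ be their common boundary. The manifold $\tilde E$ is
hyperbolic with geodesic boundary. So it is irreducible, has
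incompressible boundary, and contains no essential torus or annulus.

The manifold $\tilde H$ is a solid torus with two one-handles. Its
fundamental group is free on a longitude $x$ and generators $y_1,y_2$
running over the handles. The preimage of $J$ has two components, each
a band sum of two longitudes. They represent words
\[
J_i=x^{\pm1}y_i\,x^{\pm1}y_i^{-1},\qquad i=1,2,
\]
for some choice of the signs. Neither word is a proper power, and
$J_1$ is not conjugate to $J_2^{\pm1}$. Whatever the signs, the
Whitehead graph of the pair is the complete bipartite graph joining
$x^{\pm1}$ to $y_1^{\pm1},y_2^{\pm1}$. It is connected and has no cut
vertex. By Whitehead's lemma \cite{St}, there is no nontrivial free
splitting of $\pi_1(\tilde H)$ in which each $J_i$ is conjugate into a
factor. So every essential disc in $\tilde H$ meets $J_1\cup J_2$.

Let $N$ be the exterior of the link and $F'=F\cap N$. We have shown
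that $F'$ is incompressible on both sides. Hence $N$ is irreducible
and $\pi_1(\tilde E)$ injects into $\pi_1(N)$. In particular
$\pi_1(N)$ contains the group of a closed surface of genus three. The
group of a Seifert manifold with boundary is virtually the product of
a free group and $\mathbb Z$, so $N$ is not Seifert fibered.

Let $\mathcal T\subset N$ be an incompressible torus meeting $F'$
minimally. It cannot lie in $\tilde H$ or in $\tilde E$. So $F'$ cuts
it into incompressible annuli, none of which is parallel into $F'$.
Each annulus in $\tilde E$ is parallel to an annulus in $F$, which must
then have one of the $J_i$ as its core.

It follows that each annulus in $\tilde H$ has its boundary curves
parallel in $F$ to components of the link. They are parallel to the
same $J_i$, because $J_1$ and $J_2^{\pm1}$ are not conjugate. So they
bound an annulus in $F$. The region between the two annuli is
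irreducible and has torus boundary. Its fundamental group injects into
a free group, so it is a solid torus. Since $J_i$ is not a proper
power, the two annuli are parallel. By minimality the one in $F$
contains $J_i$.

Thus all pieces of $\mathcal T$ are parallel to annuli in $F$ around a
single $J_i$. The regions of parallelism on each side of $F$ are
nested, so $\mathcal T$ lies in a regular neighborhood of $J_i$ and is
boundary parallel. Thurston's hyperbolization theorem \cite{Th} now
shows that the interior of $N$ is hyperbolic of finite volume. \qed

\noindent{\bf Proof of Theorem \ref{main}:} The curve $J$ lifts to
closed curves in $F$, so it has an annular neighborhood
$J\times[0,1]$ in $\partial H$. The circle bundle is orientable over
this annulus. Trivialize it so that the boundary of the untwisted disc
is a constant section. We obtain
$J\times\Omega\subset\partial p^{-1}(H)$ with
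$\Omega=[0,1]\times S^1$, and the product framing extends over the
disc. Let $\tau_q$ be the diffeomorphism of Lemma \ref{twist}, with
$\vartheta$ depending only on the coordinate in $[0,1]$. Put
\[
M_q=p^{-1}(H)\cup_{\tau_q}p^{-1}(E).
\]
Since $\tau_q$ extends over $p^{-1}(H)$, the manifold $M_q$ is
diffeomorphic to the standard $S^4$.

On the other hand $\tau_q$ is a bundle map covering the $2q$-th power
of the Dehn twist along $J$. So $M_q$ maps to the orbifold $B_q$
obtained by regluing $H$ and $E$ by this power. The map is a circle
bundle away from the two poles, and is unchanged near them. We have
$B_q=N_q/\iota_q$, where $\iota_q$ is an involution with two isolated
fixed points. The manifold $N_q$ is obtained by surgery on
$J_1\cup J_2$ with coefficients $\pm1/2q$ relative to the framing given
by $F$.

By Lemma \ref{hyp} and Thurston's Dehn surgery theorem \cite{Th}, $N_q$
is hyperbolic for large $q$. Its volume is smaller than that of the
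link complement and converges to it, so infinitely many volumes occur.
By Dinkelbach and Leeb \cite{DL}, a smooth action of a finite group on
a closed hyperbolic three-manifold is smoothly conjugate to an
isometric one. Hence $B_q$ has a metric $\gamma$ of curvature $-1/4$.
By the uniqueness of equivariant tubular neighborhoods we may assume
that $(s,v)$ are geodesic polar coordinates for $\gamma$ near one pole,
and $(\pi-s,v)$ near the other.

Thus $S^4$ is a capped circle bundle over $(B_q,\gamma)$. The base is
strictly stable by Proposition \ref{strict}, and Theorem \ref{general}
applies. \qed

\Rk The part of $S^4$ outside the caps has Euler characteristic zero,
and each cap contributes one. So the two Atiyah-Hitchin manifolds
account for all of $\chi(S^4)=2$.

\medskip
In odd dimensions no caps are needed.

\medskip
\noindent{\bf Proof of Theorem \ref{odd}:} Let $a_0,\dots,a_m$ be
distinct primes larger than $m+2$, with product $d$. Let
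$a_{m+1}=kd+1$ with $k>0$ even. These numbers are odd and pairwise
coprime, and $\sum1/a_i<1$. By Brieskorn \cite{Br}, the link
\[
M=\{z_0^{a_0}+\dots+z_{m+1}^{a_{m+1}}=0\}\cap S^{2m+3}
\]
is a homotopy sphere in the finite cyclic group $bP_{2m+2}$.

We first choose $k$ so that $M$ is standard. If $m$ is even, $M$ is
standard when the characteristic polynomial of the monodromy takes a
value $\pm1$ modulo $8$ at $-1$; see \cite[Section 8]{Mi}. Here all
eigenvalues are roots of unity of odd order greater than one, so this
value is $1$.

If $m$ is odd, the class of $M$ is one eighth of the signature of the
Milnor fiber. By \cite{Br} this signature is
\[
\sum_{0<j_i<a_i}{\rm sign}\,
\sin\Big(\pi\sum_{i=0}^{m+1}\frac{j_i}{a_i}\Big).
\]
Fix $j_0,\dots,j_m$ and write $\sum_{i\le m}j_i/a_i=n+e/d$ with
integers $n$ and $0<e<d$. Exactly $k(d-e)$ values of $j_{m+1}$ satisfy
$j_{m+1}/a_{m+1}<1-e/d$, and the other $ke$ satisfy the opposite
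inequality. Their total contribution is $(-1)^nk(d-2e)$. So the
signature is divisible by $k$, and $M$ is standard if $k$ is a
multiple of $8|bP_{2m+2}|$.

The weighted circle action makes $M$ an orbifold circle bundle, with
projection $z\mapsto[z_0^{a_0}:\dots:z_{m+1}^{a_{m+1}}]$. The base $B$
is $\CP^m$, branched to order $a_i$ along $m+2$ hyperplanes $H_i$ in
general position. Its orbifold canonical class has degree
$1-\sum1/a_i>0$. By the orbifold version of the Aubin-Yau theorem (see
\cite{BGM}), $B$ has a K\"ahler metric with $\Ric=-\frac12\gamma$.

The sheaf of orbifold holomorphic vector fields is
$T_{\CP^m}(-\log\sum H_i)$. For $m+2$ hyperplanes in general position
it is isomorphic to $\Omega^1_{\CP^m}(1)$ \cite{DoK}, whose first
cohomology vanishes by the Euler sequence. Hence $B$ is strictly
stable by Proposition \ref{strict}, and Theorem \ref{general} applies
with $\Sigma$ empty. \qed

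Our method does not reach the spheres of even dimension at least six.
Their Euler characteristic rules out an orbifold circle bundle, and we
do not know a suitable replacement for the Atiyah-Hitchin cap.

\medskip
{\bf Question:} Does $S^{2m}$ carry a nonempty open set of metrics
with immortal Ricci flows for every $m\ge3$?

\end{document}
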